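\documentclass[12pt, letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{xrem}{Remark}
\newtheorem*{xrems}{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\numberwithin{equation}{section}

\begin{document}

\title{Steiner Symmetrization at a Rate Independent of the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how fast Steiner symmetrizations can turn a subset of $\R^n$ into a ball. For each $n\ge3$ we prove that $(2+o(1))\log_2(1/\eps)$ symmetrizations bring any convex body within Hausdorff distance $\eps$ of a ball, as $\eps\to0$. We also prove that the constant $2$ cannot be replaced by a number below $2(n-1)/(n+3)$. Thus the optimal rate is exponential, and in high dimension the exponent is determined up to a factor $1+O(1/n)$. The same bounds hold for bounded measurable sets, without convexity, when the error is the volume of the symmetric difference. Minkowski symmetrization obeys the same upper bound. The directions are random and, after a bounded number of steps, do not depend on the set.
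\end{abstract}

\medskip
\leftline{\footnotesize\qquad Mathematics subject classification numbers: 52A27, 52A22, 60D05}
\leftline{\footnotesize\qquad Key Words: Steiner symmetrization, rate of convergence, random reflections}

\section{Introduction}

Many geometric inequalities are proved by showing that a functional is monotone under Steiner symmetrization and then symmetrizing until the set becomes a ball. For a unit vector $u$, the symmetral $S_uA$ of a set $A\subset\R^n$ is obtained by replacing the intersection of $A$ with each line parallel to $u$ by the interval of the same length centered on $u^\perp$. Given directions $u_1,u_2,\dots$ we write
\[
A_m:=S_{u_m}\cdots S_{u_1}A .
\]
Let $B$ be the unit ball and let $|A|$ denote volume. The speed of the process is measured by the smallest number $m=N(n,\eps)$ such that every convex body $K$ with $|K|=|B|$ admits directions $u_1,\dots,u_m$ with
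\[
(1-\eps)B\subset K_m\subset(1+\eps)B .
\]
In terms of the Hausdorff distance this reads $d_H(K_m,B)\le\eps$.

The problem of determining $N(n,\eps)$ goes back to Hadwiger \cite{Ha}, who gave a bound of order $(C\sqrt n/\eps^2)^n$. Following work of Bourgain, Lindenstrauss and Milman \cite{BLM1}, Klartag and Milman \cite{KM} showed that $3n$ symmetrizations place $K$ between $cB$ and $CB$, with absolute constants $c,C$. Klartag \cite{Kl} then proved that $N(n,\eps)\le Cn^4\log^2(1/\eps)$. He conjectured the bound $Cn\log(1/\eps)$, which he established for Minkowski symmetrization. Random directions are treated in \cite{CD}, and a different method is given in \cite{FS}. In the opposite direction, Bianchi and Gronchi \cite{BG} found a lower bound of order $\log\log(1/\eps)$.

Without convexity, Burchard and Fortier \cite{BF} obtained errors that decay like a power of $m$. They asked whether Klartag's estimates extend to non-convex sets and whether the convergence is exponential. They also asked how the rate depends on the dimension, and whether it helps to adapt the directions to the set.

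We answer these questions for the best choice of directions. The rate does not deteriorate with the dimension: for small $\eps$, the number of steps is smaller than $n\log(1/\eps)$ by a factor of order $n$.

\begin{thm}\label{T:main}
For every $n\ge3$,
\[
2\,\frac{n-1}{n+3}\le\liminf_{\eps\to0}\frac{N(n,\eps)}{\log_2(1/\eps)}
\le\limsup_{\eps\to0}\frac{N(n,\eps)}{\log_2(1/\eps)}\le2 .
\]
\end{thm}

The upper bound has the form $N(n,\eps)\le(2+\eta)\log_2(1/\eps)+C(n,\eta)$. We do not estimate $C(n,\eta)$, so the theorem gives no information unless $\eps$ is small in terms of $n$.

To see where the number $2$ comes from, let $\pi_u$ be the reflection in $u^\perp$. Near the ball, $S_u$ acts on the radial function approximately as
\[
M_uf:=\tfrac12(f+f\circ\pi_u) .
\]
For uniformly distributed $u$ we have $\E\|M_uf\|_2^2=\frac12\langle f,(I+T)f\rangle$, where $Tf:=\E[f\circ\pi_u]$. Here and below, norms of functions on $S^{n-1}$ refer to the uniform probability measure $\sigma$.

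The operator $T$ resembles the random rotation that Bonetto, Loss and Vaidyanathan \cite{BLV} use to model a thermostat in the Kac model. Their operator acts diagonally on Hermite polynomials, with eigenvalues that tend to zero, so that its gap is set by the modes of lowest degree. To go beyond $L^2$ they write it as an average of the Ornstein--Uhlenbeck semigroup, and they pass to many variables with the entropic Loomis--Whitney inequality.

Our $T$ has the same structure, with spherical harmonics and the Poisson semigroup, and we borrow the semigroup average for one estimate (Lemma~\ref{L:T}). The gap of $T$ is of order $1/n$, but this is due to finitely many polynomial modes. We remove these exactly, with finitely many reflections. On what remains, the values of $f$ at the $2^m$ reflected points behave like independent random variables, and their average has size $2^{-m/2}$.

\begin{prop}\label{P:lin}
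Let $n\ge3$, let $p\ge2$ be an even integer and let $0<\eta<1/2$. There are an integer $J$ and random directions $u_1,\dots,u_J$, whose joint law is invariant under simultaneous rotations, such that every $f\in L^p(\sigma)$ of mean zero satisfies
\[
\E\|M_{u_J}\cdots M_{u_1}f\|_p^p\le2^{-(1/2-\eta)pJ}\|f\|_p^p .
\]
\end{prop}

Minkowski symmetrization $K\mapsto\frac12(K+\pi_uK)$ acts on support functions exactly as $M_u$. Define $N_{\rm Mink}(n,\eps)$ like $N(n,\eps)$, using this operation and compact convex sets with the same mean width as $B$.

\begin{cor}\label{C:mink}
For $n\ge3$ and $\eps\to0$,
\[
2\,\frac{n-1}{n+2}-o(1)\le\frac{N_{\rm Mink}(n,\eps)}{\log_2(1/\eps)}\le2+o(1) .
\]
\end{cor}

Only the upper bound in this corollary is new. For the nonlinear operation $S_u$ we prove the following two statements.

\begin{thm}\label{T:conv}
Let $n\ge3$, $0<\eta<1/2$ and $R>1$. There are a constant $C$ and a random sequence of directions, both depending only on $n,\eta,R$, such that every convex body $K\subset RB$ with $|K|=|B|$ satisfies
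\[
\E\,d_H(K_m,B)\le C\,2^{-(1/2-\eta)m}\qquad\text{for all }m .
\]
\end{thm}

\begin{thm}\label{T:meas}
Let $n\ge2$, $0<\eta<1/2$ and $R>1$. There are a constant $C$ and a random sequence of directions, both depending only on $n,\eta,R$, such that every measurable set $A\subset RB$ with $|A|=|B|$ satisfies
\[
\E\,|A_m\sd B|\le C\,2^{-(1/2-\eta)m}\qquad\text{for all }m .
\]
\end{thm}

In high dimension these exponents can hardly be improved, even if the directions are chosen with full knowledge of the set.

\begin{thm}\label{T:low}
Let $n\ge2$. There is $C=C(n)$ such that for every large $m$ there is a convex body $K$, with $\frac12B\subset K\subset B$, that satisfies
\[
|K_m\sd B'|\ge m^{-C}\,2^{-\left(\frac12+\frac2{n-1}\right)m}
\]
for all directions $u_1,\dots,u_m$ and all balls $B'$.
\end{thm}

The upper bound in Theorem~\ref{T:main} follows by applying the $3n$ symmetrizations of \cite{KM} and then Theorem~\ref{T:conv}. The lower bound follows from Theorem~\ref{T:low} after rescaling $K$, since $d_H(K_m,B)\le\eps\le1$ implies $|K_m\sd B|\le C(n)\eps$.

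\begin{xrem}
Independent uniform directions do not achieve this rate. If $K=x+B$, then $S_u$ projects the center onto $u^\perp$. By the law of large numbers, $m^{-1}\log d_H(K_m,B)$ converges to $\frac12\E\log(1-(u\cdot e_1)^2)$, which is of order $-1/n$.
\end{xrem}

Section~\ref{sec:lin} treats the linear problem, Section~\ref{sec:conv} convex bodies and Section~\ref{sec:meas} measurable sets. The lower bound is proved in Section~\ref{sec:low}, and Section~\ref{sec:end} lists some remaining questions.

\section{Approach to the Ball: Proof of the Upper Bounds}

Constants $c,C$ may depend on $n$ and on parameters that have already been fixed, but never on the set or function being symmetrized. We use two standard facts.
\begin{itemize}
\item[(S1)] $S_u$ preserves volume, inclusion and convexity, fixes centered balls, and satisfies $|S_uA\sd S_uA'|\le|A\sd A'|$.
\item[(S2)] Let $w$ be an increasing function of $|x|$ that vanishes at $|x|=1$. On each line parallel to $u$, the integral of $(1_A-1_B)w=1_{A\sd B}|w|$ does not increase when $A$ is replaced by $S_uA$.
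\end{itemize}
The first lemma allows us to start near the ball. A similar argument appears in \cite{CD}.

\begin{lem}\label{L:start}
Given $R$ and $\tau>0$, there is one finite sequence of directions that takes every measurable $A\subset RB$ with $|A|=|B|$ to a set $A'$ with $|A'\sd B|\le\tau$.
\end{lem}

\begin{proof}
Symmetrize along the $n$ coordinate axes. Almost every line parallel to an axis meets the resulting set in an interval, so a translation by $z$ changes that set by at most $C|z|$ in measure. These sets therefore form a totally bounded family in $L^1$. Choose a finite $\tau/2$-net in the family.

Each bounded measurable set can be brought arbitrarily close in measure to a centered ball by finitely many symmetrizations \cite{BLL}. Bring the first element of the net within $\tau/2$ of $B$. Extend the sequence to do the same for the image of the second element, and so on. The claim follows from (S1).
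\end{proof}

Next we remove the slow modes. We call $u_1,\dots,u_L$ a \emph{$k$-design} if $M_{u_L}\cdots M_{u_1}P$ is the $O(n)$-average of $P$ for every polynomial $P$ on $\R^n$ of degree at most $k$. Taking adjoints with respect to a Gaussian weight shows that the reversed sequence is then a $k$-design as well. The recursive use of zeros of zonal functions in the next proof is borrowed from the construction of unitary designs in \cite{BNOZ}.

\begin{lem}\label{L:design}
For all $n,k\ge1$ there is a $k$-design of length $(k+1)^{n-1}$.
\end{lem}

\begin{proof}
For $n=1$ one reflection suffices. Let $n\ge2$, and for a unit vector $e$ let $Q_e$ be the average over $O(e^\perp)$. By induction, on polynomials of degree at most $k$, $Q_e$ is a product of $(k+1)^{n-2}$ operators $M_u$ with $u\perp e$.

On homogeneous harmonics of degree $l$, $Q_e$ is the orthogonal projection onto the zonal harmonic $Z_{l,e}$. We normalize it so that $\langle Z_{l,e},Z_{l,e'}\rangle=Z_{l,e}(e')$. For $l\ge1$ it has mean zero, and hence vanishes somewhere on the sphere. Choose $e_0,\dots,e_k$ with $Z_{l,e_{l-1}}(e_l)=0$. Then $Q_{e_k}\cdots Q_{e_0}$ annihilates the harmonics of degrees $1,\dots,k$. It fixes constants and commutes with multiplication by $|x|^2$, so it is the $O(n)$-average in degree at most $k$.
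\end{proof}

\subsection{Random Reflections in $L^p$}\label{sec:lin}

In this section $n\ge3$. Let $P_s$ be the Poisson semigroup, which multiplies spherical harmonics of degree $l$ by $e^{-ls}$.

\begin{lem}\label{L:T}
With $\alpha=(n-2)/2$ we have $T=\int_0^\infty\alpha e^{-\alpha s}P_s\,ds$. If $\varphi$ vanishes outside a set of measure $\beta$, then
\[
\|T\varphi\|_2\le C\beta^{1/(2n)}\|\varphi\|_2 .
\]
\end{lem}

\begin{proof}
Since $T$ commutes with rotations, it is a scalar on the harmonics $Y$ of degree $l$. It is known \cite{Kl,CD} that $\E\|M_uY\|_2^2=\frac{n-2+l}{n-2+2l}\|Y\|_2^2$. The scalar is therefore $\alpha/(\alpha+l)$, which proves the first claim.

The operator $P_s$ is a contraction on $L^2$, and its kernel is at most $2(1-e^{-s})^{1-n}$. Splitting the integral at $s_0\le1$ gives
\[
\|T\varphi\|_2\le\alpha s_0\|\varphi\|_2+Cs_0^{1-n}\|\varphi\|_1 .
\]
Now use $\|\varphi\|_1\le\beta^{1/2}\|\varphi\|_2$ and take $s_0=\beta^{1/(2n)}$.
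\end{proof}

Let $\theta,u_1,\dots,u_j$ be independent and uniform on the sphere. To a $p$-tuple of words $\omega^1,\dots,\omega^p\in\{0,1\}^j$ we associate
\[
g_a:=\pi_{u_1}^{\omega^a_1}\cdots\pi_{u_j}^{\omega^a_j},\qquad X_a:=g_a\theta .
\]
Each $X_a$ is uniform. Since $p$ is even,
\begin{equation}\label{E:expand}
\E\|M_{u_j}\cdots M_{u_1}f\|_p^p=2^{-jp}\sum_{\omega^1,\dots,\omega^p}\E\prod_{a=1}^pf(X_a) .
\end{equation}
An interval $I\subset\{1,\dots,j\}$ \emph{isolates} $a$ if the restriction $\omega^a|_I$ is nonzero and differs from $\omega^b|_I$ for all $b\ne a$. Put $d=\dim O(n)$. We call $a$ \emph{free} if it is isolated by each of $pd+1$ disjoint intervals.

\begin{lem}\label{L:free}
If $a$ is free, then the conditional law of $X_a$ given $(X_b)_{b\ne a}$ is almost surely absolutely continuous with respect to $\sigma$.
\end{lem}

The proof combines two classical arguments: the stabilization of the dimension of products of irreducible varieties \cite{Bo}, and Goursat's lemma in the form used by Ribet \cite{Ri}. For the basic facts on real algebraic sets see \cite{BCR}.

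\begin{proof}
Let $G=O(n)^p$ and $r_i(u)=(\pi_u^{\omega_i^b})_{b\le p}\in G$. Let $V_i$ be the Zariski closure of the image of the map
\[
\Phi_i(u_1,\dots,u_i)=r_1(u_1)\cdots r_i(u_i),
\]
with $V_0$ the identity. Each $V_i$ is irreducible, because a product of spheres is. Moreover $V_{i-1}r_i(u)\subset V_i$ for every $u$. The dimension of $V_i$ can therefore increase at most $pd$ times. Hence there is an interval $I$ that isolates $a$ and on which it never increases. By irreducibility,
\[
V_{i-1}\,r_i(u)=V_i\qquad\text{for all }i\in I\text{ and all }u .
\]

Consider the closed subgroups $H_i=\{g\in G:V_ig=V_i\}$. For $i\in I$, the groups $H_{i-1}$ and $H_i$ are conjugate in $G$. Also $H_{i-1}$ contains all products $r_i(u)r_i(u')$. These generate the diagonal copy of $SO(n)$ in the coordinates $b$ with $\omega_i^b=1$.

Let $i_0=\min I-1$ and let $\mathfrak h$ be the Lie algebra of $H_{i_0}$. Conjugation acts coordinatewise. Thus for each $i\in I$, $\mathfrak h$ contains a subspace $\mathfrak d_i$ that vanishes in the coordinates with $\omega_i^b=0$ and projects onto $\mathfrak{so}(n)$ in each of the others.

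We claim that for $b\ne a$ the subspace $\mathfrak h^b=\{\xi\in\mathfrak h:\xi_b=0\}$ projects onto $\mathfrak{so}(n)$ in coordinate $a$. Pick $i\in I$ with $\omega_i^a\ne\omega_i^b$. If $\omega_i^a=1$, use $\mathfrak d_i\subset\mathfrak h^b$. Otherwise, since $\omega^a|_I\ne0$, there is an element of $\mathfrak h$ with any prescribed coordinate $a$. Subtracting an element of $\mathfrak d_i$ cancels its coordinate $b$ and leaves coordinate $a$ unchanged. This proves the claim.

An iterated bracket with one entry from each $\mathfrak h^b$, $b\ne a$, vanishes outside coordinate $a$. Since $[\mathfrak{so}(n),\mathfrak{so}(n)]=\mathfrak{so}(n)$ for $n\ge3$, such brackets span $\mathfrak{so}(n)$ in that coordinate. So $H_{i_0}$ contains the copy $G_a$ of $SO(n)$ in coordinate $a$. As $G_a$ is normal in $G$, the set $V_j$ is also invariant under $G_a$.

Let $\mu$ be the normalized Hausdorff measure of dimension $\dim V_j$ on the compact algebraic set $V_j$. It is $G_a$-invariant. Hence under $\mu\otimes\sigma$ the point $g_a\theta$ is uniform and independent of $(g_b\theta)_{b\ne a}$. Finally, the polynomial map $\Phi_j$ has rank $\dim V_j$ almost everywhere. The actual law of $(g_1,\dots,g_p)$ is therefore absolutely continuous with respect to $\mu$, and the lemma follows.
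\end{proof}

\begin{lem}\label{L:high}
There is $C=C(n,p)$ with the following property. For every $j$ there is $k$ such that every $f\in L^p$ orthogonal to the harmonics of degree at most $k$ satisfies
\[
\E\|M_{u_j}\cdots M_{u_1}f\|_p^p\le Cj^C\,2^{-jp/2}\|f\|_p^p .
\]
\end{lem}

\begin{proof}
Let $\|f\|_p\le1$. By H\"older's inequality each expectation in \eqref{E:expand} is at most $1$ in absolute value.

We first count the tuples with no free index. For each $a$, scan from left to right. Whenever the current interval first isolates $a$, mark its last position and begin a new interval. This marks at most $pd$ positions. Delete the at most $p^2d$ positions marked for the various $a$. None of the remaining intervals isolates any index. On each of them every nonzero restricted word occurs at least twice, so there are at most $p/2$ distinct ones. The marked positions, their letters and the patterns of equalities can be chosen in at most $Cj^C$ ways. Hence there are at most $Cj^C2^{jp/2}$ such tuples.

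It remains to show that the term of a tuple with a free index $a$ tends to zero as $k\to\infty$, uniformly in $f$. Take any sequence $f_k$ of admissible functions. It converges weakly to zero in $L^p$.

Fix $\Lambda>1$ and put $\varphi=|f_k|^{p/2}1_{\{|f_k|>\Lambda\}}$ and $\psi=|f_k|^{p/2}$. For $b\ne a$ choose $i$ with $\omega_i^a\ne\omega_i^b$, and condition on all directions except $u_i$. The conditional expectation of $\varphi(X_b)\psi(X_a)$ has the form $\langle T(\varphi\circ O),\psi\circ O'\rangle$ with $O,O'\in O(n)$. By Lemma~\ref{L:T} it is at most $C\Lambda^{-p/(2n)}$. By H\"older's inequality we may thus replace each factor $f_k(X_b)$, $b\ne a$, by $(f_k1_{\{|f_k|\le\Lambda\}})(X_b)$, at a cost of $C\Lambda^{-1/n}$. If $\varrho$ is the random conditional density from Lemma~\ref{L:free}, we obtain
\begin{equation}\label{E:trunc}
\Bigl|\E\prod_{b=1}^pf_k(X_b)\Bigr|\le C\Lambda^{-1/n}+\Lambda^{p-1}\,\E\Bigl|\int f_k\,\varrho\,d\sigma\Bigr| .
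\end{equation}
Write $\varrho=\min(\varrho,t)+(\varrho-t)_+$. The contribution of the first part to the last expectation tends to zero as $k\to\infty$, by weak convergence and dominated convergence. The second part contributes at most $\|\E(\varrho-t)_+\|_{p/(p-1)}$. This tends to zero as $t\to\infty$, because $\E\varrho=1$. Letting $k\to\infty$ and then $\Lambda\to\infty$ in \eqref{E:trunc} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lin}]
Choose $j$ with $Cj^C\le2^{\eta pj/2}$, and let $k$ be given by Lemma~\ref{L:high}. Begin with a uniformly rotated $k$-design, of length $L$. It removes the harmonics of degree at most $k$ from $f$ and does not increase $\|f\|_p$. Follow it by $qj$ independent uniform directions. Each $M_u$ preserves the degree of a harmonic, so Lemma~\ref{L:high} applies $q$ times and gives the factor $2^{-(1-\eta)pqj/2}$. Take $J=L+qj$ with $q$ large.
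\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:mink}]
After $n$ orthogonal symmetrizations the set is origin symmetric, and hence contained in $CB$. From then on its support function is $1+f$, where $f$ has mean zero and Lipschitz constant at most $C$. Therefore $\|f\|_\infty^{p+n-1}\le C\|f\|_p^p$. The upper bound follows by iterating Proposition~\ref{P:lin} with $p$ large and $\eta$ small.

As observed in \cite{Kl}, $m$ Minkowski symmetrizations turn a segment into a sum of $2^m$ segments. By \cite{BLM2}, a sum of segments within distance $\eps$ of $B$ has at least $c\,\eps^{-2(n-1)/(n+2)}$ summands. This gives the lower bound.
\end{proof}

\subsection{Approach to the Ball in Hausdorff Distance}\label{sec:conv}

Let $K$ be a convex body with radial function $1+f$, and suppose that $\|f\|_\infty\le\eps\le\frac14$. An outer normal at a boundary point makes an angle with the radius whose cosine is at least $(1-\eps)/(1+\eps)$. Hence $f$ has Lipschitz constant at most $C\sqrt\eps$. Taking $\eps=\|f\|_\infty$, we get
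\begin{equation}\label{E:interp}
\|f\|_\infty^{p+(n-1)/2}\le C\|f\|_p^p .
\end{equation}
The approximation of $S_u$ by $M_u$ fails near the equator $u^\perp$. The next lemma bounds the error there by the part of $f$ that lives in the zone $E_u=\{\theta:|\theta\cdot u|\le2\kappa\}$.

\begin{lem}\label{L:approx}
Let $p$ be even and $0<\kappa<\frac14$, and let $1+f^*$ be the radial function of $S_uK$. If $\eps$ is small enough in terms of $n,p,\kappa$, then
\[
\|f^*-M_uf\|_p\le\kappa\|f\|_p+C\|f1_{E_u}\|_p ,
\]
where $C$ does not depend on $\kappa$.
\end{lem}

\begin{proof}
Both $f^*$ and $M_uf$ are invariant under $\pi_u$, and $\|f^*\|_\infty\le\eps$. Suppose first that $\theta\cdot u\ge\kappa$, and put $F=|f(\theta)|+|f(\pi_u\theta)|$. Write
\[
x=(1+f^*(\theta))\theta=y+tu,\qquad y\perp u .
\]
Then $t\ge\kappa/2$ and $|y|<1-\eps$. So the chord of $K$ over $y$ has endpoints $x_\pm=y+(z\pm t)u$ for some $z$, and
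\begin{equation}\label{E:chord}
4zt=|x_+|^2-|x_-|^2,\qquad|x|^2=\tfrac12\bigl(|x_+|^2+|x_-|^2\bigr)-z^2 .
\end{equation}
Put $e_\pm=|x_\pm|-1$. Since $x_+=x+zu$ and $x_-=\pi_ux+zu$, the Lipschitz bound gives
\[
|e_+-f(\theta)|+|e_--f(\pi_u\theta)|\le C\sqrt\eps\,|z| .
\]
The first identity in \eqref{E:chord} now yields $|z|\le C_\kappa(F+\sqrt\eps\,|z|)$, and hence $|z|\le C_\kappa F$ for small $\eps$. Since $F\le2\eps$, the second identity yields
\[
|f^*(\theta)-M_uf(\theta)|\le C_\kappa\sqrt\eps\,F .
\]
This accounts for the first term in the lemma.

For the remaining directions apply (S2) with $w=(|x|-1)^{p-1}$, and integrate over the lines with $|y|^2\ge1-2\kappa^2$. For small $\eps$, these lines cover all points of $S_uK\sd B$ whose direction satisfies $|\theta\cdot u|\le\kappa$. They meet $K\sd B$ only at points whose direction lies in $E_u$. Polar coordinates give
\[
\int_{|\theta\cdot u|\le\kappa}|f^*|^p\,d\sigma\le C\int_{E_u}|f|^p\,d\sigma .
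\]
The same bound holds for $M_uf$, by convexity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:conv}]
We may assume $\eta<\frac14$. Take $u_1,\dots,u_J$ from Proposition~\ref{P:lin}, and suppose first that $d_H(K,B)\le\eps$ with $\eps$ small. By (S1) the same holds for all $K_i$. Let $1+f_i$ be the radial function of $K_i$, and put $\tilde f_i=M_{u_i}\cdots M_{u_1}f_0$. Lemma~\ref{L:approx} gives
\[
\|f_i-\tilde f_i\|_p\le C\|f_{i-1}-\tilde f_{i-1}\|_p+\kappa\|f_0\|_p+C\|\tilde f_{i-1}1_{E_{u_i}}\|_p .
\]
The function $\tilde f_{i-1}$ is an average of functions $f_0\circ g$, where $g$ is a product of some of the earlier reflections. We have $\|(f_0\circ g)1_{E_{u_i}}\|_p=\|f_01_{E_{gu_i}}\|_p$, and $gu_i$ is uniform because the joint law is rotation invariant. Thus $\E\|\tilde f_{i-1}1_{E_{u_i}}\|_p^p\le C\kappa\|f_0\|_p^p$. By induction,
\[
\bigl(\E\|f_J-\tilde f_J\|_p^p\bigr)^{1/p}\le C_J\,\kappa^{1/p}\|f_0\|_p .
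\]
Moreover $\int(1+f_0)^nd\sigma=1$, so $|\int f_0\,d\sigma|\le C\eps\|f_0\|_p$. Apply Proposition~\ref{P:lin} to $f_0$ minus its mean. Choosing first $\kappa$ and then $\eps$ small, we find
\begin{equation}\label{E:block}
\E\|f_J\|_p^p\le2^{-(1/2-2\eta)pJ}\|f_0\|_p^p .
\end{equation}

A convex body that is close to $B$ in measure is close to it in Hausdorff distance. Lemma~\ref{L:start} therefore provides one finite sequence that brings every admissible $K$ within distance $\eps$ of $B$. Follow it by independent copies of $u_1,\dots,u_J$. By \eqref{E:block}, \eqref{E:interp} and the monotonicity of $d_H(K_m,B)$,
\[
\E\,d_H(K_m,B)^{p+(n-1)/2}\le C\,2^{-(1/2-2\eta)pm} .
\]
Since $p$ can be arbitrarily large and $\eta$ arbitrarily small, Jensen's inequality proves the theorem.
\end{proof}

\begin{xrem}
For $n=2$, $T$ is the projection onto the constants, so Proposition~\ref{P:lin} holds with $p=2$. The argument above then gives the upper bound of Theorem~\ref{T:main} with $5/2$ in place of $2$.
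\end{xrem}

\subsection{Approach to the Ball in Measure}\label{sec:meas}

In this section $n\ge2$. A measurable set cannot be described by a radial function. As in \cite{BF,CD}, we follow instead the integral of a radial weight. We expand it to second order around the ball, in the spirit of \cite{Fu}.

Let $A\subset RB$ with $|A|=|B|$, and put $h=1_A-1_B$. Given $\eta>0$, fix $\lambda$ so large that $\E e^{-\lambda(u\cdot e_1)^2}\le\eta$ for uniform $u$. Set
\[
w(q):=\frac{e^{\lambda q}-1}\lambda,\qquad\delta(A):=\int h(x)\,w(|x|^2-1)\,dx .
\]
The integrand is nonnegative, and $\delta(S_uA)\le\delta(A)$ by (S2). On $RB$ the weight $|w(|x|^2-1)|$ is comparable to $\bigl||x|^2-1\bigr|$. The shell $\bigl||x|^2-1\bigr|\le\tau$ has volume at most $C\tau$, so $\|h\|_1\le C\tau+C\delta(A)/\tau$ for all $\tau>0$. Hence
\begin{equation}\label{E:compare}
c\|h\|_1^2\le\delta(A)\le C\|h\|_1 .
\end{equation}
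The slow modes are measured by $\mu_k(A):=\max_P|\int hP|$, where $P$ runs over the monomials of degree at most $k$. They evolve linearly, up to an error of order $\delta(A)$.

\begin{lem}\label{L:mom}
Let $P$ be a polynomial and $h^*=1_{S_uA}-1_B$. Then, uniformly in $u$,
\[
\Bigl|\int h^*P-\int h\,M_uP\Bigr|\le C_P\,\delta(A) .
\]
Consequently, if $u_1,\dots,u_L$ is a $k$-design and $i\ge L$, then $\mu_k(A_i)\le C_{i,k}\,\delta(A)$ for any choice of the later directions.
\end{lem}

\begin{proof}
By symmetry $\int h^*P=\int h^*M_uP$. Write $x=y+tu$ with $y\perp u$. Then $M_uP$ is a polynomial in $y$ and $t^2$. On $RB$ it differs from its value at $t^2=(1-|y|^2)_+$ by at most $C\bigl||x|^2-1\bigr|$. That value depends only on $y$, and $h^*-h$ integrates to zero on each line. Thus $|\int(h^*-h)M_uP|\le C(\delta(A)+\delta(S_uA))$, which is the first claim.

Iterating, the moment of $1_{A_i}-1_B$ against $P$ equals $\int h\,M_{u_1}\cdots M_{u_i}P+O(\delta(A))$. If $\deg P\le k$ and $i\ge L$, the polynomial in this integral is radial. It is then a constant plus $O(\bigl||x|^2-1\bigr|)$. Since $\int h=0$, the second claim follows.
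\end{proof}

Apart from these modes, a random direction halves $\delta$.

\begin{prop}\label{P:half}
There are $k$, $C$ and $\delta_0>0$ such that, if $\delta(A)\le\delta_0$ and $u$ is uniform, then
\[
\E\,\delta(S_uA)\le\bigl(\tfrac12+4\eta\bigr)\delta(A)+C\mu_k(A)^2 .
\]
\end{prop}

\begin{proof}
Write $\delta=\delta(A)$. For a line $\{y+tu\}$ with $y\perp u$, set
\[
D=\int h\,w(|x|^2-1)\,dt,\qquad Z=\int|h|\,dt,\qquad z_\pm=\int_{\pm t>0}h\,dt,\qquad z=z_++z_- .
\]
Let $D^*\le D$ be the analogue of $D$ for $S_uA$. Let $[\,\cdot\,]$ denote integration over $y\in u^\perp$ followed by expectation in $u$. Then $[D]=\delta$ and $[D^*]=\E\,\delta(S_uA)$.

For the line through a fixed point $x$ in a uniform direction,
\[
\E Z=C\int|h(x')|\,|x-x'|^{1-n}dx'\le C\|h\|_1^{1/n} .
\]
By Fubini's theorem and \eqref{E:compare}, it follows that
\begin{equation}\label{E:DZ}
[DZ]\le C\delta^{1+1/(2n)} .
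\end{equation}
We distinguish three kinds of lines.

\emph{Nearly tangent lines.} Fix $\kappa>0$ so small that, for every $x\in RB$, the random line through $x$ satisfies $\bigl||y|^2-1\bigr|\le2\kappa$ with probability at most $\eta$. This is possible because $|y|^2=|x|^2-(x\cdot u)^2$ and the law of $(u\cdot e_1)^2$ has no atoms. These lines contribute at most $\eta\delta$ to $[D]$, and hence to $[D^*]$.

\emph{Outer lines.} If $|y|^2>1+2\kappa$, then $z=Z\le CD$, and
\[
D^*\le z\,w(|y|^2-1)+Cz^3\le z\,w(|y|^2-1)+CDZ .
\]
For $x$ on such a line, $w(|y|^2-1)\le e^{-\lambda(x\cdot u)^2}w(|x|^2-1)$ and $|x|>1$. By the choice of $\lambda$, these lines contribute at most $\eta\delta+C[DZ]$.

\emph{Inner lines.} Suppose that $s^2:=1-|y|^2\ge\kappa$, with $s>0$. Since $|t^2-s^2|\ge s\bigl||t|-s\bigr|$, we have $Z^2\le CD$. Put
\[
\Psi(\zeta)=\int_s^{s+\zeta}w(t^2-s^2)\,dt=s\zeta^2+O(|\zeta|^3) .
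\]
Then $D^*=2\Psi(z/2)$. The half-line $\pm t>0$ meets $A$ in a set of length $s+z_\pm$, and the weight increases with $|t|$. Therefore $D\ge\Psi(z_+)+\Psi(z_-)$. Combining these facts,
\[
D^*\le\tfrac12D+s\,z_+z_-+CDZ .
\]

Let $\chi$ be a continuous function of $|y|^2$ with values in $[0,1]$, equal to $1$ for $|y|^2\le1-2\kappa$ and to $0$ for $|y|^2\ge1-\kappa$. We use the last estimate for $\chi D^*$ and the first two for $(1-\chi)D^*$. This gives
\begin{equation}\label{E:three}
[D^*]\le\bigl(\tfrac12+2\eta\bigr)\delta+C[DZ]+[\chi s\,z_+z_-] .
\end{equation}

The last term plays the role of $\frac12\langle f,Tf\rangle$. Let $h_0$ be the restriction of $h$ to the shell $\Sigma=\{\bigl||x|^2-1\bigr|\le\kappa/2\}$. On each line $\int|h-h_0|\,dt\le CD$. So replacing $h$ by $h_0$ changes $z_+z_-$ by at most $CDZ$, and $\|h-h_0\|_1\le C\delta$. After this replacement, polar coordinates turn the last term of \eqref{E:three} into
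\[
\iint h_0(x)h_0(x')\,\Gamma(x,x')\,dx\,dx',\qquad
\Gamma(x,x')=\frac{\chi s\,1_{\{t>0>t'\}}}{|S^{n-1}|\,|x-x'|^{n-1}} .
\]
Here $u=(x-x')/|x-x'|$, $x=y+tu$ and $x'=y+t'u$.

For $x,x'\in\Sigma$ and $\chi\ne0$, both $t^2$ and $t'^2$ are at least $\kappa/2$. Hence $\Gamma$ vanishes near the diagonal and is continuous on $\Sigma\times\Sigma$. Approximate it uniformly, within $\eta'$, by a polynomial of some degree $k$. The double integral is then at most
\[
\eta'\|h\|_1^2+C(\mu_k(A)+\delta)^2 .
\]
By \eqref{E:compare} we can choose $\eta'$ so that the first term is at most $\eta\delta$. The proposition now follows from \eqref{E:DZ} and \eqref{E:three}, for $\delta_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:meas}]
Consider a block formed by a $k$-design of length $L$, followed by $q$ independent uniform directions. If $\delta(A)\le\delta_0$, Lemma~\ref{L:mom} and Proposition~\ref{P:half} give
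\[
\E\,\delta(A_{L+q})\le\bigl(\tfrac12+4\eta\bigr)^q\delta(A)+C_q\,\delta(A)^2 .
\]
Choose $q$ large and then $\delta_1\le\delta_0$ small. For $\delta(A)\le\delta_1$ the right side is then at most $(\frac12+5\eta)^{L+q}\delta(A)$.

Use Lemma~\ref{L:start} to reach $\delta\le\delta_1$, and continue with independent blocks. Since $\delta$ never increases, $\E\,\delta(A_m)\le C(\frac12+5\eta)^m$ for all $m$. As $\eta$ is arbitrary, \eqref{E:compare} proves the theorem.
\end{proof}

\section{Persistence of Fluctuations}\label{sec:low}

We now prove the lower bound by removing small caps from the ball at random. After $m$ symmetrizations, the boundary in a given direction depends on only about $2^m$ of the caps. Conservation of volume then forces it to fluctuate. Random signs on disjoint bumps go back to Bakhvalov's lower bounds for randomized quadrature \cite{Ba}.

\begin{lem}\label{L:local}
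Let $0<r<1$ and $a=r^2/2$, and consider convex bodies with $(1-a)B\subset K\subset B$. Fix $u_1,\dots,u_m$ and a point $x$ with $1-a<|x|\le1$. Whether $x\in K_m$ is determined by the part of $K$ within distance $mr$ of the points $\pi_{u_1}^{\omega_1}\cdots\pi_{u_m}^{\omega_m}x$, $\omega\in\{0,1\}^m$.
\end{lem}

\begin{proof}
On each side of $u^\perp$, the line through $x$ parallel to $u$ meets the shell $B\setminus(1-a)B$ in an interval of length at most $\sqrt{1-(1-a)^2}\le r$. One of these intervals contains $x$ and the other contains $\pi_ux$. The chord of $K$ on this line is determined by its intersection with them. This is the case $m=1$. The general case follows by induction, since the inclusions are preserved.
\end{proof}

To handle all sequences of directions at once we use the bounded differences inequality. It follows from Han's inequality, which is the entropic Loomis--Whitney inequality used in \cite{BLV}; see \cite[Theorem 6.2]{BoLM}. It states that if $Y$ is a function of $q$ independent variables, and changing one variable changes $Y$ by at most $v$, then
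\begin{equation}\label{E:bd}
\mathbb P(Y\le\E Y-t)\le e^{-2t^2/(qv^2)} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:low}]
Constants in this proof depend only on $n$. Let $r$ be small and $a=r^2/2$. Choose a maximal $4r$-separated set $\theta_1,\dots,\theta_q$ on the sphere, so that $q\asymp r^{1-n}$. The caps $\{x\in B:x\cdot\theta_b>1-a\}$ lie within distance $r$ of their centers and are disjoint. Each has volume $v\asymp r^{n+1}$, so $qv\asymp a$.

Let $\xi_1,\dots,\xi_q$ be independent uniform signs. Remove from $B$ the caps with $\xi_b=-1$. The result is a random convex body $K$ with $(1-a)B\subset K\subset B$.

Fix directions $u_1,\dots,u_m$ and a ball $B'$. With $dS$ the surface measure, put
\[
F(\theta)=\int_{1-a}^1(1_{K_m}-1_{B'})(\rho\theta)\,\rho^{n-1}d\rho,\qquad Y=\int|F|\,dS .
\]
Then $|F|\le a$ and $Y\le|K_m\sd B'|$. By Lemma~\ref{L:local}, $F(\theta)$ depends only on the $\xi_b$ with $b$ in a deterministic set $\mathcal N(\theta)$, whose size is at most
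\[
D:=Cm^{n-1}2^m .
\]
Since volume is conserved, $\int F\,dS$ is a constant plus $\frac v2\sum_b\xi_b$. Moreover $\E[F(\theta)\xi_b]=0$ for $b\notin\mathcal N(\theta)$. With $W(\theta)=\sum_{b\in\mathcal N(\theta)}\xi_b$, it follows that
\[
\frac{qv}2=\int\E[FW]\,dS\le m\sqrt D\;\E Y+CaD\,e^{-m^2/2} .
\]
In the last step we used $|W|\le D$ and Hoeffding's bound $\mathbb P(|W|>m\sqrt D)\le2e^{-m^2/2}$. For large $m$ the last term is at most $qv/4$, and so
\[
\E Y\ge2\tau,\qquad\tau:=\frac{qv}{8m\sqrt D} .
\]
By (S1), changing one sign changes $Y$ by at most $v$. Choose $r$ so that $q\asymp m^5D$. Then \eqref{E:bd} gives
\begin{equation}\label{E:one}
\mathbb P\bigl(|K_m\sd B'|\le\tau\bigr)\le e^{-cq/(m^2D)}\le e^{-cm^3},
\end{equation}
while
\[
\tau\asymp\frac{q^{-2/(n-1)}}{m\sqrt D}\ge m^{-C}\,2^{-\left(\frac12+\frac2{n-1}\right)m} .
\]

It remains to make \eqref{E:one} uniform in the directions and the ball. Let $K'$ be convex with $\frac12B\subset K'\subset B$. Any rotation $O$ satisfies $|OK'\sd K'|\le C\|O-I\|$. Since $S_{Ou}K'=OS_uO^{-1}K'$, it follows that $|S_uK'\sd S_{u'}K'|\le C|u-u'|$. By (S1), moving each direction to a $2^{-3m}$-net of the sphere changes $K_m$ by at most $Cm2^{-3m}$ in measure. This is $o(\tau)$.

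A ball that is not contained in $5B$ differs from $K_m$ by at least $c$ in measure. The balls in $5B$ have a $2^{-3m}$-net in $L^1$ with at most $e^{Cm}$ elements. Altogether we need \eqref{E:one} for at most $e^{Cm^2}$ choices. For large $m$, some realization of $K$ avoids all these events. It satisfies $|K_m\sd B'|\ge\tau/2$ for all directions and all balls.
\end{proof}

\begin{xrem}
In high dimension the randomness in Theorem~\ref{T:conv} cannot be removed. Given $u_1,\dots,u_m$ and a direction $\theta$, choose $r$ with $2D\le q\le CD$, and remove exactly the caps with $b\notin\mathcal N(\theta)$. By Lemma~\ref{L:local}, $K_m$ contains $\theta$. But the ball of the same volume has radius at most $1-cD^{-2/(n-1)}$. Hence one deterministic sequence that achieves Hausdorff error $\eps$ for all convex bodies near $B$ has length at least $(\frac{n-1}2-o(1))\log_2(1/\eps)$.
\end{xrem}

\section{Conclusion and Future Work}\label{sec:end}

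Once a set is close to a ball, well chosen Steiner symmetrizations divide the error by almost $\sqrt2$ per step. In high dimension no choice does substantially better in the worst case. Convexity is not needed for convergence in measure at this rate, and knowledge of the set improves the worst-case exponent by at most a factor $1+O(1/n)$.

Two questions remain. The first is the exact constant in a fixed dimension. We do not know whether $N(n,\eps)/\log_2(1/\eps)$ converges. A limit below $2$ would seem to require $m$ reflections whose $2^m$ products spread a point over the sphere much more evenly than independent sampling does.

The second is how small $\eps$ must be before this rate sets in. The designs of Lemma~\ref{L:design} have length exponential in $n$, and the degree $k$ in Lemma~\ref{L:high} comes from a limiting argument. It would be interesting to know whether $N(n,\eps)\le n^C+C\log(1/\eps)$ with an absolute constant $C$.

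\begin{thebibliography}{99}

\bibitem{Ba} N.~S. Bakhvalov. On the approximate calculation of multiple integrals. \emph{Vestnik Moskov. Univ.} 4 (1959), 3--18. English translation: \emph{J. Complexity} 31 (2015), 502--516.

\bibitem{BNOZ} E.~Bannai, Y.~Nakata, T.~Okuda and D.~Zhao. Explicit construction of exact unitary designs. \emph{Adv. Math.} 405 (2022), 108457.

\bibitem{BG} G.~Bianchi and P.~Gronchi. Steiner symmetrals and their distance from a ball. \emph{Israel J. Math.} 135 (2003), 181--192.

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{BLV} F.~Bonetto, M.~Loss and R.~Vaidyanathan. The Kac model coupled to a thermostat. \emph{J. Stat. Phys.} 156 (2014), 647--667.

\bibitem{Bo} A.~Borel. \emph{Linear Algebraic Groups}, 2nd ed. Springer, 1991.

\bibitem{BoLM} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

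\bibitem{BLM1} J.~Bourgain, J.~Lindenstrauss and V.~Milman. Estimates related to Steiner symmetrizations. \emph{Lecture Notes in Math.} 1376, Springer, 1989, 264--273.

\bibitem{BLM2} J.~Bourgain, J.~Lindenstrauss and V.~Milman. Approximation of zonoids by zonotopes. \emph{Acta Math.} 162 (1989), 73--141.

\bibitem{BLL} H.~J. Brascamp, E.~H. Lieb and J.~M. Luttinger. A general rearrangement inequality for multiple integrals. \emph{J. Funct. Anal.} 17 (1974), 227--237.

\bibitem{BF} A.~Burchard and M.~Fortier. Random polarizations. \emph{Adv. Math.} 234 (2013), 550--573.

\bibitem{CD} D.~Coupier and Yu.~Davydov. Random symmetrizations of convex bodies. \emph{Adv. in Appl. Probab.} 46 (2014), 603--621.

\bibitem{FS} D.~I. Florentin and A.~Segal. Stability and rate of convergence of the Steiner symmetrization. arXiv:1505.03550.

\bibitem{Fu} B.~Fuglede. Stability in the isoperimetric problem for convex or nearly spherical domains in $\R^n$. \emph{Trans. Amer. Math. Soc.} 314 (1989), 619--638.

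\bibitem{Ha} H.~Hadwiger. Einfache Herleitung der isoperimetrischen Ungleichung f\"ur abgeschlossene Punktmengen. \emph{Math. Ann.} 124 (1952), 158--160.

\bibitem{Kl} B.~Klartag. Rate of convergence of geometric symmetrizations. \emph{Geom. Funct. Anal.} 14 (2004), 1322--1338.

\bibitem{KM} B.~Klartag and V.~Milman. Isomorphic Steiner symmetrization. \emph{Invent. Math.} 153 (2003), 463--485.

\bibitem{Ri} K.~A. Ribet. Galois action on division points of Abelian varieties with real multiplications. \emph{Amer. J. Math.} 98 (1976), 751--804.

\end{thebibliography}

\end{document}
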